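\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb,mathrsfs,amsmath,amsthm}

\newcommand{\Q}{\mathbb Q}
\newcommand{\Qlb}{\overline{\mathbb Q}_\ell}
\newcommand{\kb}{\bar k}
\newcommand{\co}{\mathcal O}
\newcommand{\m}{\mathfrak m}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cH}{\mathcal H}
\newcommand{\cI}{\mathcal I}
\newcommand{\cK}{\mathcal K}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cP}{\mathcal P}
\newcommand{\cT}{\mathcal T}
\newcommand{\cU}{\mathcal U}
\newcommand{\cV}{\mathcal V}
\newcommand{\cW}{\mathcal W}
\newcommand{\cX}{\mathcal X}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\fS}{\mathfrak S}
\newcommand{\fo}{\mathfrak o}
\newcommand{\one}{\mathbf 1}
\newcommand{\tw}[1]{\langle #1\rangle}
\newcommand{\Sha}{\mathrm{Sha}}
\newcommand{\Sht}{\mathrm{Sht}}
\newcommand{\Bun}{\mathrm{Bun}}
\newcommand{\Pic}{\mathrm{Pic}}
\newcommand{\Fr}{\mathrm{Fr}}
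\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\Gal}{\mathrm{Gal}}
\newcommand{\PGL}{\mathrm{PGL}}
\newcommand{\rank}{\operatorname{rank}}
\newcommand{\ord}{\operatorname{ord}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{bigtheorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\renewcommand{\thebigtheorem}{\Alph{bigtheorem}}

\begin{document}

\title[Determinant cycles over function fields]{Determinant cycles and the Birch and Swinnerton-Dyer conjecture over function fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $E$ be an elliptic curve of analytic rank $r$ over a global function field $F$ of characteristic at least $5$. We prove that if $E(F)$ contains $r-1$ independent points then it contains $r$, so that the conjecture of Birch and Swinnerton-Dyer holds for $E$. More generally, the Tate-Shafarevich group of $E$ never has corank one.

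The missing point is extracted from an algebraic cycle on the $r$-th power of the elliptic surface. We obtain this cycle from a Heegner-Drinfeld cycle, using a geometric theta correspondence to separate the legs of a shtuka.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $k$ be a finite field with $q$ elements, of characteristic $p\ge5$, and let $F$ be the function field of a smooth projective geometrically connected curve $X$ over $k$. For an elliptic curve $E$ over $F$, Tate \cite{Ta} proved that
\[
\rank E(F)\le r:=\ord_{s=1}L(E/F,s).
\]
Equality holds if and only if $\Sha(E/F)[\ell^\infty]$ is finite for some prime $\ell$, and then the full conjecture of Birch and Swinnerton-Dyer holds, leading coefficient included \cite{Ta,Mi,KT}. What is missing is a supply of points. Heegner points provide one when $r=1$; see \cite{Ul,YZ2,Qiu}.

Yun and Zhang \cite{YZ1,YZ2} expressed the higher derivatives of the $L$-function as self-intersections of Heegner-Drinfeld cycles on moduli spaces of shtukas, and Howard and Shnidman \cite{HS} computed the intersection of the cycles attached to two different quadratic extensions. These cycles do not live on $E$, and the problem of moving them there is raised in \cite[\S1.3]{YZ2}. Logan and Weinstein \cite{LW} conjectured that correspondences doing so exist, and constructed them in some cases of conductor of degree four. Even so, the cycles were expected to give only the determinant of the Selmer group, and no points, when $r>1$ \cite[\S1.5]{LW}.

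Our aim is to move the cycles to $E$ and to obtain points from them, in every analytic rank.

\subsection{Statement of the results}

The conjecture is known for isotrivial curves, and we assume that $E$ is not isotrivial. Let $S\to X$ be its minimal elliptic surface. For $\ell\ne p$ let $V$ be the local system $H^1(E_{\bar F},\Q_\ell)$ on the locus of good reduction, with extension $j_*V$ to $X$, and set
\[
M=H^1(X_{\kb},j_*V)(1)\subset H^2(S_{\kb},\Q_\ell(1)).
\]
The geometric Frobenius $\Fr$ is an isometry of $M$, and $L(E/F,s)=\det(1-q^{1-s}\Fr\mid M)$. Write $M_1=M_1(E/F)$ for the generalized eigenspace with eigenvalue $1$. It has dimension $r$, and the divisor classes in it span $E(F)\otimes\Q_\ell$.

\begin{bigtheorem}\label{thm:A}
The line $\bigwedge^rM_1\subset H^{2r}(S^r_{\kb},\Q_\ell(r))$ is spanned by the class of an algebraic cycle on $S^r$.
\end{bigtheorem}

Intersecting this cycle with points that are already known produces a new one.

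\begin{bigtheorem}\label{thm:B}
For every prime $\ell$, including $\ell=p$, the corank of $\Sha(E/F)[\ell^\infty]$ is different from $1$. Moreover:
\begin{enumerate}
\item If $\rank E(F)\ge r-1$, then $\rank E(F)=r$ and the full conjecture of Birch and Swinnerton-Dyer holds for $E/F$. The same is true if, for one $\ell$, the corank of the $\ell^\infty$-Selmer group is at most $\rank E(F)+1$.
\item If $\rank E(F)\ge r-3$, then the $\ell^\infty$-Selmer group has corank $r$ for every $\ell$.
\end{enumerate}
\end{bigtheorem}

For example, a curve of analytic rank two with one point of infinite order has a second, independent one. Because determinants are multiplicative, Theorem \ref{thm:A} also gives points over non-solvable extensions without any point being known in advance.

\begin{bigtheorem}\label{thm:C}
Let $K/F$ be a finite Galois extension, and let $\tau$ be a representation of $\Gal(K/F)$ whose character is an integral combination of permutation characters. If $\ord_{s=1}L(E,\tau,s)=1$, then $\Hom_{\Gal(K/F)}(\tau,E(K)\otimes\mathbb C)$ has dimension one.
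\end{bigtheorem}

The hypothesis on the character holds for every representation of a symmetric group.

\begin{remark}
We obtain no new points when two or more are missing. In particular the conjecture remains open for $r\ge2$.
\end{remark}

\subsection{Earlier work and the method}

In \cite[\S1.3.1]{YZ2}, Yun and Zhang announced that, granting a description of the cohomology of shtukas over the bad places, the first nonzero Heegner-Drinfeld class spans the determinant of the Selmer group. They also announced, on the same assumption, that Selmer rank one implies $r=1$ and that $r=3$ implies Selmer rank three. These two consequences are the cases of Theorem \ref{thm:B} that use no known points, and they should be credited to them. The relations of Proposition \ref{prop:relations} are also theirs; see Liu and Wang \cite[\S3]{LiW}, who interpret them by a Clifford algebra. We prove the relations here, and avoid the assumption by a weight argument. That correspondences with $S^r$ would make the determinant algebraic is pointed out in \cite[\S1.5]{LW}.

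The main work is to construct those correspondences, in the generic form of Theorem \ref{thm:modular}. Shimizu's theta kernel \cite{Sh} on $\PGL_2^3$ is spectrally supported on the triples $(\pi,\pi,\pi)$. We realize it as a motive, lifting the theta sheaf of Lysenko \cite{Ly}; compare the multiplication kernels of Kontsevich \cite{Ko}. Its Hecke symmetry is given by algebraic classes, which are generically the Euler classes of Edidin and Graham \cite{EG}. Taking traces as in \cite{FYZ,FK} gives cycles on products of three moduli spaces of shtukas, and these cycles distribute the legs of one factor among the other two. Repeating this leaves only Drinfeld modular curves, which map to $E$ by the theorems of Drinfeld and Zarhin.

\subsection{Notation}

Cohomology is geometric, with coefficients in $\Qlb$ for a fixed $\ell\ne p$, except in \S\ref{ss:BC}. A class, or a map between cohomology groups, is \emph{algebraic} if it is a linear combination of those given by algebraic cycles over an algebraic closure. The projectors of $H^*(S_{\kb})$ onto $M$ and $M_1$ are algebraic: the complement of $M$ in $H^2$ is spanned by divisors, and the second projector is a polynomial in $\Fr$ on $M$. We abbreviate $(n)[2n]$ to $\tw n$, and write $\doteq$ for equality up to a nonzero locally constant factor.

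\section{Quadratic forms and the theta motive}\label{s:theta}

In this section all stacks are over $\kb$. We use \'etale motives with coefficients in $\overline\Q\subset\Qlb$ and their six operations \cite{CD}, extended to stacks by smooth descent \cite{FK}. Recall that the motivic cohomology of a smooth scheme vanishes in negative weight, and consists of the locally constant functions in weight zero. Fix a nontrivial character $\psi$ of $k$, and write $\psi(f)$ for the Artin-Schreier motive of a function $f$.

\subsection{Symmetric complexes}

A \emph{symmetric complex} is a perfect complex $\cK$ with a symmetric isomorphism $\cK\cong\cK^\vee[-1]$ which is locally the complex $[\cV\to\cV^\vee]$, in degrees $0$ and $1$, of a quadratic bundle $(\cV,Q)$. We call such a $\cV$, with the identification, a \emph{presentation}. The \emph{corank} of $\cK$ at a point is $\dim H^0(\cK)$. An \emph{orientation} is a line bundle $\fo$ with $\fo^2\cong\det\cK$. Let $\fS$ be the (higher Artin) stack of oriented symmetric complexes. Its open substack of corank zero is $B\mu_2$, and we let $\mathcal L$ be the sign motive on it.

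A \emph{surgery} on $\cK$, in the sense of Ranicki \cite{Ra}, is a vector bundle $W$ with a map $W[-1]\to\cK$ and a nullhomotopy of the induced symmetric form. If $\cK$ is presented by $\cV$, this amounts to a quadratic bundle $\cV_+\supset\cV$ with $\cV_+/\cV=W$. The result of the surgery is the complex $\cK'$ presented by $\cV_+$, oriented by $\fo\otimes\det W$. Surgeries are reversible, so a presentation is the same as a surgery with acyclic result. The maps $W[-1]\to\cK$ form a smooth stack, and the nullhomotopies form a torsor under $\Sym^2W^\vee$. Hence surgeries and presentations of a given rank form smooth stacks over $\fS$. In particular the affine spaces $\Sym_n$ of quadratic forms of even rank $n$ form a smooth atlas of $\fS$.

We need two examples. Lagrangian subbundles $G,\Lambda$ of a symplectic bundle $(\cP,\omega)$ give the complex $[G\to\cP/\Lambda]$. Replacing $\Lambda$ by a Lagrangian $\Lambda'$ which meets it in a subbundle is a surgery with $W=(\Lambda+\Lambda')/\Lambda$. Secondly, if $\cM$ is a family of bundles on $X$ with a symplectic form valued in $\Omega=\Omega^1_X$, then $R\Gamma(X,\cM)$ is a symmetric complex. Over a quasi-compact base it is of the first kind, with
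\begin{equation}\label{eq:finite}
\cP=H^0(\cM(D)/\cM(-D)),\quad G=H^0(\cM(D)),\quad\Lambda=H^0(\cM/\cM(-D))
\end{equation}
for a large divisor $D$.

For a quadratic bundle $\pi:\cV\to Z$ of rank $2m$, set
\[
\Theta(\cV)=(\pi_!\psi(Q))^+\tw m,
\]
where $+$ denotes invariants under $v\mapsto-v$. If $\cC\subset\cV$ is an isotropic subbundle and $\cV\to\cC^\vee$ is surjective, then restriction to $\cC^\perp$ and integration along $\cC$ give
\begin{equation}\label{eq:reduction}
\Theta(\cV)\cong\Theta(\cC^\perp/\cC).
\end{equation}
Thus for nondegenerate $Q$ the motive $\Theta(\cV)$ is the sign motive of the discriminant cover. If $\cV\subset\cV_+$ has corank two, restriction gives a map $\mathrm{res}:\Theta(\cV_+)\to\Theta(\cV)\tw1$.

\subsection{The theta motive}

Let $Z$ be a scheme smooth over $\fS$. The locus $Z_i$ of corank $i$ is smooth of codimension $c_i=i(i+1)/2$. Call a constructible motive on $Z$ \emph{admissible} if its $*$- and $!$-restrictions to $Z_i$ vanish for odd $i$, and are \'etale locally isomorphic to $\one\tw{-i/2}$ and $\one\tw{i/2-c_i}$, respectively, for even $i$.

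\begin{lemma}\label{lem:rigid}
Let $Z$ have two smooth maps to $\fS$, and let $P'$ and $P$ be admissible for the first and the second. Let $Z^\circ$ be the locus where both coranks vanish. Then
\[
R\Hom_Z(P',P\tw w)\cong R\Hom_{Z^\circ}(P',P\tw w)
\]
in each of the following cases:
\begin{enumerate}
\item $w=0$ and the two maps are equal;
\item $w=1$ and the locus where both coranks equal $2$ has codimension at least $4$.
\end{enumerate}
\end{lemma}

\begin{proof}
Cut $Z\smallsetminus Z^\circ$ into smooth locally closed pieces $a:A\to Z$ on which the coranks $i',i$ are constant. It suffices to show that $R\Hom_A(a^*P',a^!P\tw w)=0$. This is clear if $i$ or $i'$ is odd. Otherwise the complex is, \'etale locally on $A$, motivic cohomology of weight $w+(i+i')/2-\operatorname{codim}A$. We have $\operatorname{codim}A\ge\max(c_i,c_{i'})$. This makes the weight negative, except possibly when $w=1$ and $i=i'=2$, which is covered by the hypothesis.
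\end{proof}

\begin{proposition}\label{prop:theta}
\begin{enumerate}
\item There is a unique extension $\theta$ of $\mathcal L$ to $\fS$ which is admissible on every smooth chart. For a presentation $\cV$ of even rank, over any base, $\theta\cong\Theta(\cV)\otimes s(\cV)$, where $s(\cV)$ is the sign motive comparing the orientations $\fo$ and $\det\cV$.
\item On the stack of surgeries of rank two there is a morphism
\[
e:\theta(\cK')\to\theta(\cK)\tw1
\]
such that $e\doteq\mathrm{res}$ in every presentation $\cV\subset\cV_+$ of even rank.
\end{enumerate}
\end{proposition}

\begin{proof}
We first check that $\Theta$ is admissible on $\Sym_n$. On the stratum of corank $i$, the radical contributes $\one\tw{-i}$ to $\pi_!\psi(Q)$. If $i$ is even, the nondegenerate quotient contributes a sign motive twisted by $\tw{-(n-i)/2}$. If $i$ is odd, it contributes a motive on which $-1$ acts by $-1$. This gives the $*$-restrictions.

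Let $g:N\to\Sym_n$ be the universal projective quadric. Blowing up the origin of $\cV/\pm1$ shows that $\Theta\tw{1-n/2}$ is the primitive summand of $g_*\one$, that is, the orthogonal complement of the powers of the hyperplane class. As $N$ is smooth and $g$ is proper, $\Theta$ is Verdier self-dual up to the twist by $\dim\Sym_n$. This gives the $!$-restrictions.

By Lemma \ref{lem:rigid}(1), on each smooth chart the space of admissible extensions of $\mathcal L$ is empty or contractible. It is locally nonempty, since it contains $\Theta(\cV)\otimes s(\cV)$. So the local extensions glue. The formula in (1) holds on the stack of all presentations, which is smooth over $\fS$, and hence over any base.

The stack of rank two surgeries has charts $\Sym_{n+2}$, with the two maps given by $Q|_{\cV}$ and $Q$. Lemma \ref{lem:rigid}(2) applies, because a general extension of a form of corank two is nondegenerate. Where $\cK$ and $\cK'$ are acyclic, use the presentations $0\subset W$ and define $e$ to be $\mathrm{res}$. By the lemma it extends uniquely. On the stack of all presentations $\cV\subset\cV_+$, the maps $e$ and $\mathrm{res}$ agree up to sign on the acyclic locus, where $\cV_+=\cV\perp W$. By the lemma again they agree everywhere.
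\end{proof}

The uniqueness in (1) also gives an isomorphism $\Fr^*\theta\cong\theta$. It agrees with the natural one on $\Theta(\cV)\otimes s(\cV)$ up to a locally constant factor.

\subsection{Composition of surgeries}

Let $G,\Lambda,\Lambda''$ be Lagrangians in $\cP$ over a smooth base $Z$, with $\Lambda\cap\Lambda''$ of corank $d\in\{0,2\}$ in $\Lambda$. Orient $[G\to\cP/\Lambda]$. Let $e''$ be the map $e$ of the surgery from $\Lambda$ to $\Lambda''$ if $d=2$, and the identity if $d=0$.

\begin{proposition}\label{prop:compose}
Let $h:Z'\to Z$ be a product of $2-d/2$ bundles of projective lines. Let $\Lambda'$ be a Lagrangian over $Z'$ meeting each of $\Lambda,\Lambda''$ in corank two. Suppose that
\[
\cC=(\Lambda\cap\Lambda'')/(\Lambda\cap\Lambda'\cap\Lambda'')
\]
is a bundle of rank $2-d/2$ whose top Chern class has nonzero degree on the fibers of $h$. Then $\int_he\circ e\doteq e''$.
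\end{proposition}

\begin{proof}
We may replace $Z$ by the bundle of all oriented choices of $G$. Its two maps to $\fS$ are smooth. When $d=2$, a general $G$ meeting $\Lambda$ in a plane is transverse to $\Lambda''$. By Lemma \ref{lem:rigid} we may therefore restrict to the locus where $G$ is transverse to $\Lambda$.

There we start from the zero presentation. The two successive surgeries give the quadratic bundle of rank four (compare \cite{Th})
\[
\cV_2=\frac{\{(g,\lambda,\lambda',\lambda'')\in G\oplus\Lambda\oplus\Lambda'\oplus\Lambda'':g+\lambda+\lambda'+\lambda''=0\}}{(\Lambda\cap\Lambda')\oplus(\Lambda'\cap\Lambda'')},
\]
with $Q=\omega(\lambda,\lambda')+\omega(\lambda,\lambda'')+\omega(\lambda',\lambda'')$, and $e\circ e$ is restriction to its zero section.

The map $\mu\mapsto(0,\mu,0,-\mu)$ embeds $\cC$ as an isotropic subbundle. It pairs with $\cV_2$ by $2\omega(\mu,\lambda')$, so $\cV_2\to\cC^\vee$ is surjective. The vectors with $\lambda'=0$ are orthogonal to $\cC$ and have rank $d+\rank\cC=4-\rank\cC$. They therefore make up $\cC^\perp$, and $\cC^\perp/\cC$ is the presentation given by the direct surgery.

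Restriction to zero factors through $\cC^\perp$ and then through $\cC$. Under \eqref{eq:reduction} it is thus the restriction to zero on $\cC^\perp/\cC$, multiplied by the Euler class of $\cC$. So $e\circ e\doteq c_{\rm top}(\cC)\,e''$, and we integrate.
\end{proof}

\section{The cohomological calculation}\label{s:cohomology}

Until \S\ref{ss:A}, assume that $E$ is semistable. Let $\Sigma$ be its set of bad places and set $U=X\smallsetminus\Sigma$. The geometric monodromy of $V$ is Zariski dense in $\mathrm{SL}_2$. Fix a geometrically connected double cover $\nu:X'\to X$ in which $\Sigma$ splits, with involution $\sigma$ and function field $F'$.

\subsection{Shtukas and Heegner-Drinfeld cycles}

Let $\Bun$ be the stack of $\PGL_2$-bundles with Iwahori structure at $\Sigma$. A point is a pair of rank two bundles $\cE^\sharp\subset\cE$, whose quotient is a line bundle on $\Sigma$, up to twisting by $\Pic_X$. For even $r$, the stack $f:\Sht^r\to X^r$ classifies chains
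\[
\cE_0\subset\cE_1\subset\cdots\subset\cE_r\cong\Fr(\cE_0)
\]
of such pairs, in which the $j$-th inclusion has colength one at the leg $x_j$. It is a Deligne-Mumford stack, smooth of relative dimension $r$ over $U^r$ \cite{YZ2}.

Choose a place of $X'$ above each place of $\Sigma$. Pushing forward line bundles $\mathcal A$ on $X'$ with $\Fr(\mathcal A)\cong\mathcal A(x_1+\dots+x_r)$ in $\Pic_{X'}/\Pic_X$ defines the Heegner-Drinfeld cycle $\cZ_r$ on $\Sht'^r=\Sht^r\times_{X^r}X'^r$. It is the image of a finite \'etale cover of $X'^r$.

Let $\mathscr H$ be the spherical Hecke algebra away from $\Sigma$, and let $\m$ be the maximal ideal of the automorphic representation attached to $E$. Let $\m'\ne\m$ be its twist by $(-1)^{\deg}$. The following is \cite[Theorems 1.1 and 1.2]{YZ2}, with $\Sigma_\infty=\emptyset$ and $\mu=\mu'$.

\begin{theorem}[Yun-Zhang]\label{thm:YZ}
The localization $H_c^{2r}(\Sht'^r)_\m$ is a finite-dimensional direct summand of $H_c^{2r}(\Sht'^r)$. The integer $\ord_{s=1}L(E/F',s)$ is even, and when $r$ is equal to it the component of $[\cZ_r]$ in this summand has nonzero self-intersection.
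\end{theorem}

\subsection{Spectral decomposition}

For a level $\Sigma_0\subset\Sigma$, let $\cH^b_r$ be the sheaf $R^bf_!\Qlb$ on $(X\smallsetminus\Sigma_0)^r$ formed with Iwahori structure at $\Sigma_0$ only. We use three known facts.
\begin{itemize}
\item $\cH^b_r$ is ind-lisse, and its stalk is finitely generated over the Hecke algebra at any one good place. Monodromy and partial Frobenius define a Hecke-linear action on it of $r$ copies of the Weil group of $X\smallsetminus\Sigma_0$ \cite{X1,X2}.
\item Permutations of the legs act on $\cH^b_r$, extending the evident identifications where the legs are distinct. On $x_j=x_{j+1}$, the $(-1)$-eigenspace of the transposition is identified with $\cH^{b-2}_{r-2}(-1)$ by the \emph{creation} map \cite[\S\S1--5]{Laf}. This map is given by the locus where the two steps undo each other, which is a $\mathbb P^1$-bundle over $\Sht^{r-2}$.
\item In each copy of the Weil group, the Frobenius at a good place $w$ is a root of $Y^2-T_wY+q_w$ \cite[\S\S6--7]{Laf}.
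\end{itemize}
We work with the unshifted constant sheaf, on which the geometric action of permutations is the one given by the modified commutativity constraint of \cite{Laf}. The next result is a variant of the decomposition in \cite{LZ}.

\begin{proposition}\label{prop:spectral}
\begin{enumerate}
\item The localization $(\cH^b_r)_\m$ vanishes unless $b=r$ and $\Sigma_0=\Sigma$. This remains true if finitely many more places are omitted from $\mathscr H$.
\item For $\Sigma_0=\Sigma$, the localization $(\cH^r_r)_\m$ is a direct summand killed by $\m$. It is isomorphic to $V^{\boxtimes r}$, compatibly with the Weil groups and with permutations. The isomorphisms can be chosen so that creation inserts a fixed generator of $\bigwedge^2V$.
\item For $\Sigma_0=\Sigma$, every map of sheaves $\cH^r_r\to V^{\boxtimes r}$ on $U_{\kb}^r$ factors through the summand $\cI_r=(\cH^r_r)_\m\oplus(\cH^r_r)_{\m'}$.
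\end{enumerate}
\end{proposition}

\begin{proof}
The quotient $\cH^b_r/\m$ is finite-dimensional. By the congruence relation and Chebotarev's theorem, each element of each Weil group is a root of its characteristic polynomial on $V$. By \cite{BLR} it follows that $\cH^b_r/\m=V^{\boxtimes r}\otimes N^b_r$, with trivial action on $N_r^b$.

A transposition acts by permuting two copies of $V$ and by an involution of $N^b_r$, with eigenspaces $N^\pm$. In the two legs concerned, its $(-1)$-eigenspace is $(\bigwedge^2V\otimes N^+)\oplus(\Sym^2V\otimes N^-)$. This is the image of creation, and so has trivial geometric monodromy along the diagonal. Hence $N^-=0$ and $N^b_r\cong N^{b-2}_{r-2}$.

For $r=0$ we have the space of finitely supported functions on $\Bun(k)$, in degree zero. Since $\m$ is not Eisenstein, its localization is the line of the newform if $\Sigma_0=\Sigma$, and is zero otherwise. Nakayama's lemma now gives (1). It also shows that $(\cH^r_r)_\m$ is generated, under $\mathscr H$ and the Weil groups, by the class created from the newform. It is therefore killed by $\m$. As $\m$ is then an isolated point of the support, (2) follows.

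For (3), divide $\cH_r^r$ by the common kernel of all such maps. The quotient has the form $V^{\boxtimes r}\otimes N$, and an element of degree $n$ in the first Weil group acts on $N$ by $\phi^n$ for an automorphism $\phi$. Put $\phi_w=\phi^{\deg w}$. Comparing the congruence relation with the characteristic polynomial $Y^2-a_wY+q_w$ of $\Fr_w$ on $V$ gives
\[
\Fr_w\otimes(a_w\phi_w^2-T_w\phi_w)+1\otimes q_w(1-\phi_w^2)=0.
\]
The places where $\Fr_w$ is not scalar have density one, so $\phi^2=1$. Then $T_w=a_w\phi_w$ for all $w$, which proves the claim.
\end{proof}

\subsection{The fibers over the bad places}

Theorem \ref{thm:YZ} concerns all of $X'^r$, while Proposition \ref{prop:spectral} says nothing about legs in $\Sigma$. The next lemma bridges the two.

\begin{lemma}\label{lem:bad}
If $x\in X^r(\kb)$ has a coordinate over $\Sigma$, then $H^b_c(\Sht^r_x)_\m$ has weights at most $b-1$.
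\end{lemma}

\begin{proof}
Suppose that the $j$-th leg is at a geometric point $v$ over $\Sigma$. As $\cE_{j-1}^\sharp\subset\cE_{j-1}\cap\cE_j^\sharp$, one of the closed conditions
\[
(0)\quad\cE_j^\sharp=\cE_{j-1},\qquad\qquad(1)\quad\cE_{j-1}^\sharp=\cE_j(-v)
\]
holds near $v$. The first determines the Iwahori line of $\cE_j$ from the modification, and leaves that of $\cE_{j-1}$ unconstrained. The second does the reverse. Choosing a condition for each leg over $\Sigma$ gives a cover of $\Sht^r_x$ by closed substacks $Z$. The kernel of $H^b_c(\Sht^r_x)\to\bigoplus H^b_c(Z)$ is a quotient of $H_c^{b-1}$ of a sheaf of weight zero, so it has weights at most $b-1$ by \cite{De2}. It remains to prove that $H^*_c(Z)_\m=0$. For this we may omit the places below the legs from $\mathscr H$.

Legs at distinct geometric points can be interchanged. Partial Frobenius is a universal homeomorphism which moves the first leg to the end and applies $\Fr$ to it. With these two operations we arrange that the legs over each place of $\Sigma$ are consecutive and lie at a single geometric point $v$. They give a word in the letters $0,1$. We can also rotate this word, and so assume that it starts with $0$ or consists only of $1$'s.

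The Iwahori lines at the conjugates of $v$ are determined by those at $v$, and the last line at $v$ is identified with the first by a power of Frobenius. Each line at $v$ is then of one of three kinds. It is free if it lies between the letters $1,0$. It is determined once if it lies between equal letters. It is determined twice if it lies between the letters $0,1$, which by our rotation does not happen at the ends of the word. In the third case the two determinations agree exactly when $\cE_{j+1}=\cE_{j-1}(v)$. The two steps then undo each other, and deleting them is a $\mathbb P^1$-bundle.

Thus, up to universal homeomorphisms, $Z$ is a tower of $\mathbb P^1$-bundles over a fiber of a stack of shtukas of level $\Sigma_0\subsetneq\Sigma$ with no legs over $\Sigma_0$. All the maps are Hecke equivariant, and Proposition \ref{prop:spectral}(1) applies.
\end{proof}

\subsection{The Clifford relations}

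In this subsection $M$ and $M_1$ are formed for $E/F'$. Let $U'\subset X'$ be the preimage of $U$ with the ramification points removed. By Proposition \ref{prop:spectral} and the Leray spectral sequence,
\[
H^{2r}(U'^r,Rf_!\Qlb)_\m(r)=H^1(U',V)(1)^{\otimes r}.
\]
Let $z_r$ be the class of $\cZ_r$ here. The space $H^1(U',V)(1)$ has weights at least zero, and its part of weight zero is $M$. As $z_r$ is fixed by Frobenius, it lies in $M^{\otimes r}$.

\begin{proposition}\label{prop:nonzero}
If $r=\ord_{s=1}L(E/F',s)$, then $z_r\neq0$.
\end{proposition}

\begin{proof}
By Lemma \ref{lem:bad} and \cite{De2}, the localization at $\m$ of $H^{2r}_c$ of the part of $\Sht'^r$ with some leg over $\Sigma$ has weights less than $2r$. So the $\m$-component of $[\cZ_r]$ comes from the compactly supported cohomology of the part lying over $\nu^{-1}(U)^r$. Its self-intersection therefore vanishes if its image in $H^1(\nu^{-1}(U),V)^{\otimes r}$ does. By Theorem \ref{thm:YZ} this image is nonzero. Finally, restriction from $\nu^{-1}(U)$ to $U'$ is injective on $H^1$.
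\end{proof}

Let $b(m,m')$ be the cup product of $m$ and $\sigma m'$. This is a nondegenerate symmetric form on $M$, invariant under $\Fr$. Use it to view each $z_r$ as a multilinear form.

\begin{proposition}\label{prop:relations}
There are a constant $\kappa\ne0$ and an element $\phi\in\{\Fr,\Fr^{-1}\}$ such that, for all even $r\geq 2$,
\begin{align}
z_r(\dots,m,m',\dots)+z_r(\dots,m',m,\dots)&=\kappa\,b(m,m')\,z_{r-2}(\dots,\dots),\label{eq:cliff}\\
z_r(m_1,m_2,\dots,m_r)&=-z_r(m_2,\dots,m_r,\phi m_1).\label{eq:cyc}
\end{align}
\end{proposition}

\begin{proof}
Work over $U'^r$. The stacks for the two orderings of the legs $j,j+1$ are the two small resolutions of the stack which forgets $\cE_j$, and that stack is locally the product of a smooth space and a three-dimensional quadric cone. They are thus related by a family of Atiyah flops, centered on the codimension two locus where the two steps undo each other. The transposition acts through the blow-up of this center: this correspondence induces the identity where the legs are distinct, and by smallness that property determines it.

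The preimage of the center in $\cZ_r$ is the reduced divisor $x_{j+1}=\sigma x_j$. Since $\co(x+\sigma x)$ comes from $X$, this divisor is $\cZ_{r-2}\times U'$. By the blow-up formula \cite[Theorem 6.7]{Fu}, the flop carries $[\cZ_r]$ to $[\cZ_r]$ plus the class of the exceptional $\mathbb P^1$-bundle over this divisor. The extra term is obtained from $z_{r-2}$ by creation and pushforward along the graph of $\sigma$. By Proposition \ref{prop:spectral}(2) and Poincar\'e duality, it is a fixed nonzero multiple of $b\otimes z_{r-2}$. The transposition permutes the copies of $V$ without sign, and exchanges two factors of degree one in the cohomology of $U'^r$. It therefore acts on $M^{\otimes r}$ by minus the interchange. This proves \eqref{eq:cliff}.

The partial Frobenius which moves the first leg to the end has degree $q^2$ on $\Sht'^r$, and maps $\cZ_r$ to itself with degree $q$. It therefore pulls back $[\cZ_r]$ to $q[\cZ_r]$. On $M^{\otimes r}$ it acts by $q\Fr$ on one factor, combined with a cyclic permutation of Koszul sign $(-1)^{r-1}=-1$. This proves \eqref{eq:cyc}.
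\end{proof}

\section{Theta cycles on moduli spaces of shtukas}\label{s:cycles}

In this section we assume in addition that $\deg\Sigma$ is even, and that $E$ has split multiplicative reduction at some place. Fix a geometric point $\infty$ over such a place. We work over $\kb$, and set $Y=\Bun^3$.

\subsection{A symplectic bundle}

Let $\widetilde\cX$ classify triples of rank two bundles $\cE_1,\cE_2,\cE_3$ with Iwahori structures, together with an isomorphism $\bigotimes\det\cE_a\cong\Omega$. Let $\cX$ be its quotient by the twists by triples of line bundles with trivial product. The map $\rho:\cX\to Y$ is a $\Bun_{\mu_2}$-torsor over the four components of even total degree. In particular it is proper and \'etale.

The bundle $\cM_0=\cE_1\otimes\cE_2\otimes\cE_3$ is symplectic with values in $\Omega$. We modify it at $\Sigma$. At a point of $\Sigma$, filter each $\cE_a$ by $\frac12\mathbb Z$, with $\cE_a$ in degree $0$, with $\cE_a^\sharp$ in degree $\frac12$, and with a uniformizer raising degrees by $1$. Let $\cM$ be the step of degree $\frac12$ in the tensor product filtration. It is obtained from $\cM_0$ by the surgery along the tensor product of the three Iwahori lines, and is again symplectic. It depends only on the point of $\cX$.

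Let $w$ be the Atkin-Lehner involution of $\Bun$ at $\infty$, which shifts the filtration there by $\frac12$. Shifting $\cE_2$ and $\cE_3$ in opposite directions lifts $1\times w\times w$ to $\cX$, and does not change $\cM$. We let $\Phi$ denote either $\Fr$ or $(1\times w\times w)\circ\Fr$.

For $\{a,b,c\}=\{1,2,3\}$, a \emph{modification of type $ab$} at $x\in U$ enlarges $\cE_a$ and shrinks $\cE_b$, each by length one at $x$. These form a $\mathbb P^1\times\mathbb P^1$-bundle over $\cX\times U$, pulled back from $Y\times U$. After a twist, the reverse of such a modification is again of type $ab$. The effect on $R\Gamma(X,\cM)$ is a surgery of rank two, with
\begin{equation}\label{eq:W}
W=(\cE_a'/\cE_a)\otimes(\cE_b'/\cE_b(-x))\otimes\cE_{c,x}.
\end{equation}

Write $\lambda=\det R\Gamma$. A line subbundle $B\subset\cE_1$, in constant position relative to the Iwahori lines, gives a Lagrangian subbundle $\cN\subset\cM$ which is generically $B\otimes\cE_2\otimes\cE_3$. By Serre duality $\lambda(\cM/\cN)$ is an orientation of $R\Gamma(X,\cM)$.

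\begin{lemma}\label{lem:orient}
There is an orientation of $R\Gamma(X,\cM)$ on $\cX$ whose pullback to each of these stacks of subbundles $B$ is isomorphic to $\lambda(\cM/\cN)$. It is preserved, up to isomorphism, by $\Phi$ and by the surgeries \eqref{eq:W}.
\end{lemma}

\begin{proof}
First consider $\cM_0$ on $\widetilde\cX$. Put $A=\cE_1/B$ and $\cW_0=\cE_2\otimes\cE_3$, so that $\det\cW_0\cong(\Omega A^{-1}B^{-1})^2$. Up to constant lines, Deligne's Riemann-Roch isomorphisms \cite{De1} give
\[
\lambda(A\otimes\cW_0)\cong\lambda(\cW_0)\otimes\langle A,B\rangle^{-2}\cong\lambda(\cW_0)\otimes\lambda(\cE_1)^2\otimes\lambda(\det\cE_1)^{-2},
\]
and identify the square of the right side with $\lambda(\cM_0)$. Take the right side as orientation. On the stack of all $B$ of given degree, it has the same underlying line bundle as the orientation $\lambda(A\otimes\cW_0)$. The units on that stack are locally constant, so the two orientations are isomorphic.

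Now suppose that $\cM$ and $\cM'$ differ by a modification $W$, with $\cN$ and $\cN'$ generically equal and in constant position. Then $W$ is an extension of the part by which $\cM/\cN$ grows by the part by which $\cN$ grows, and the latter is dual to the part by which $\cM/\cN$ shrinks. So $\lambda(\cM'/\cN')\cong\lambda(\cM/\cN)\otimes\det W$ as orientations. Applied at $\Sigma$, this gives an orientation for $\cM$ with the stated property.

The remaining assertions, and invariance under twisting by $\Pic^0_X\times\Pic^0_X$, say that certain $\mu_2$-torsors are trivial. By what we have just shown, they become trivial after choosing $B$ transverse to the Iwahori lines and to the modification. Over a quasi-compact open, the choices of such a $B$ of fixed very negative degree form a smooth cover with geometrically connected fibers. So the torsors are trivial. Finally, each component of $\cX$ is the quotient of a component of $\widetilde\cX$ by the connected group $\Pic^0_X\times\Pic^0_X$. A trivialization normalized at the identity is automatically a descent datum, so the orientation descends.
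\end{proof}

We thus have a map $\cX\to\fS$, and we define $\cT=\rho_*\theta$ on $Y$. It comes with an isomorphism $\Phi^*\cT\cong\cT$. On the stack of modifications of type $ab$, with its projections $p_0,p_1$ to $Y$, the map $e$ of the reverse surgery gives
\[
u_{ab}:p_0^*\cT\to p_1^*\cT\tw1.
\]

\begin{lemma}\label{lem:fuse}
Consider two successive modifications at the same point $x$, over a quasi-compact open of $Y$.
\begin{enumerate}
\item If both have type $13$ and the second undoes the first, then the integral of $u_{13}\circ u_{13}$ over the $\mathbb P^1\times\mathbb P^1$ of intermediate choices is $\doteq\mathrm{id}$.
\item If they have types $12$ and $13$ and the second undoes the first on $\cE_1$, then the integral of $u_{13}\circ u_{12}$ over the $\mathbb P^1$ of intermediate choices is $\doteq u_{23}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Apply Proposition \ref{prop:compose} to \eqref{eq:finite}. In (1), $\cC$ is dual to \eqref{eq:W}, so $c_2(\cC)$ has degree $2$. In (2), choose bases of the $\cE_a$ near $x$ adapted to the modifications. The three lattices are then spanned by multiples of the eight pure tensors. On one hyperbolic pair of pure tensors the first and last lattices agree while the middle one differs, and $\cC$ is spanned by one member of this pair. Its factor in $\cE_1$ runs through a tautological line bundle on $\mathbb P^1$, so $\cC$ has degree $\pm1$.
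\end{proof}

\subsection{The theta cycles}

Fix a list of $r$ types. Let $H$ be the stack of chains of modifications of these types, with its map $h=(p_0,p_r,x):H\to Y\times Y\times U^r$. The locus $p_r=\Phi p_0$ is a product of three stacks of shtukas, in which a leg of type $ab$ is shared by the factors $a$ and $b$. Call its structure map to $U^r$ also $f$. It has relative dimension $2r$.

Composing the maps $u_{ab}$ gives $p_0^*\cT\to p_r^*\cT\tw r$. Since $(p_r,x)$ is smooth of relative dimension $2r$, the K\"unneth formula converts this to
\[
h_!\one\to\mathbb D\cT\boxtimes\cT\boxtimes\one\tw{-r}.
\]
Restrict to the graph of $\Phi$, use $\Phi^*\cT\cong\cT$, and evaluate $\mathbb D\cT\otimes\cT\to\omega_Y$. By adjunction we obtain
\[
c:f_!\one\to\one\tw{-r}.
\]
This is the trace of \cite{FK}. It is the class of an algebraic cycle of codimension $r$ on the product of the three stacks, and its $\ell$-adic realization is a functional on $R^{2r}f_!\Qlb$.

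The construction commutes with base change on $U^r$, and is natural in the kernel $h_!\one$. Creation is induced by a map of kernels over the diagonal, namely pullback to the locus where two steps undo each other, followed by the Gysin map. Precomposing with it means restricting to that locus and integrating over its fibers. Lemma \ref{lem:fuse} therefore gives
\begin{equation}\label{eq:fuse}
c\circ\text{creation}\doteq c_{\rm fused},
\end{equation}
where the fused list is obtained by deleting two adjacent legs of type $13$, or by replacing adjacent legs of types $12,13$ by one of type $23$. The factor hidden in $\doteq$ depends only on the parities of the degrees of the $\cE_a$.

\subsection{A Fourier coefficient}

Suppose that every leg has type $23$. The first factor is then the discrete groupoid $\Bun(k)$, and the other two are copies of one stack of shtukas. For $t\in k=H^1(X,\Omega)$, let $\cE_{1,t}$ be the corresponding extension of $\co$ by $\Omega$, with the Iwahori lines given by $\Omega$. Let $c_t$ be the pullback of $c$ to the point $\cE_{1,t}$ of the first factor.

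\begin{proposition}\label{prop:fourier}
In the cohomology of the geometric generic fiber,
\[
\sum_{t\in k}\psi(-t)\,c_t\doteq[\text{\rm diagonal}].
\]
\end{proposition}

\begin{proof}
We use three properties of traces of cohomological correspondences. They commute with smooth pullback \cite[\S6]{FK}, so that we may add level structure on a quasi-compact open and work with schemes. They commute with proper pushforward \cite[Proposition 1.2.5]{Va}. And if a correspondence is contracting near a closed subscheme, the trace along that subscheme is the trace of the restriction \cite[Theorem 2.1.3]{Va}. A Frobenius twisted correspondence is contracting near every Frobenius-stable subscheme whose two preimages under the untwisted correspondence agree. In particular, $c_t$ is the trace of the restriction of $\cT$ to $\{\cE_{1,t}\}\times\Bun^2$.

Take $B=\Omega\subset\cE_{1,t}$ and $\cW=\cM/\cN$. Then $\cW\subset\cE_2\otimes\cE_3$ is the sheaf of maps $\varphi:\cE_2^\vee\to\cE_3$ respecting the Iwahori lines, and $\det\varphi$ is a constant for every global section $\varphi$. Choose a large $k$-rational divisor $D$ away from $\Sigma$ and the legs, and set $A_0=H^0(\cW(D))$ and $A_1=H^0(\cW(D)|_D)$. Represent the generator of $H^1(\Omega)$ by a polar part $\eta$ at a further place $o$. The resulting \v Cech complex for $\cM$ is the presentation
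\[
\cV=A_0\oplus A_1^\vee,\qquad Q(\varphi,\xi)=\xi(\varphi|_D)+t\,\mathrm{Res}_o(\eta\det\varphi);
\]
this is the Schr\"odinger model of \cite[\S5]{Ly}. It is defined over the whole affine line of $t$'s, compatibly with $\Phi$. Its rank is congruent to $\chi(\cW)\equiv\deg\Sigma$ modulo $2$, and so is even. By Lemma \ref{lem:orient} the motive $s(\cV)$ is trivial.

Let $\pi:Z\to\Bun^2$ classify the pairs $(\cE_2,\cE_3)$ with $\bigotimes\det\cE_a\cong\Omega$, together with a section $\varphi$ of $\cW$, modulo opposite twists. Integrating over $\xi$, we find that the restriction of $\cT$ is $\pi_!\psi(t\det\varphi)$, up to a locally constant twist. The superscript $+$ has disappeared because $\rho_*$ takes invariants under the automorphism $-1$ of $\cE_2$.

Under a modification of type $23$, the sheaf $\cW$ changes to a sheaf $\cW'$ with $\cW\cap\cW'$ of colength one in both. The presentation $\cV_+$ is obtained by allowing $\varphi$ to lie in $(\cW+\cW')(D)$, and adding one coordinate to $\xi$ which forces $\varphi$ back into $\cW'$. Setting this coordinate to zero gives a Gysin map. By Proposition \ref{prop:theta}(2), therefore, $u_{23}$ is restriction to the sections of $\cW\cap\cW'$ followed by the Gysin map of that hyperplane. In other words, it is the pushforward of a correspondence $u_Z$ on the constant sheaf of $Z$, independent of $t$, tensored with the identity of $\psi(t\det\varphi)$. All of these identifications hold up to factors that are locally constant, and hence independent of $t$.

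Compactify $Z$ by taking the projective closure of the space of sections. The correspondence extends and preserves the boundary, so after the Frobenius twist it is contracting there. Hence
\[
c_t\doteq\pi_*\big(\psi(t\det\varphi)\cdot\mathrm{Tr}(u_Z)\big),
\]
where now $\det\varphi$ is a locally constant $k$-valued function on the fixed locus. The sum over $t$ isolates the part where $\det\varphi=1$. The open substack $\det\varphi\ne0$ of $Z$ is $\Bun\times\mathbb G_m$, mapping to $\Bun^2$ by the diagonal, and on it $u_Z$ is the fundamental class of the usual Hecke stack. This meets the graph of Frobenius transversally. Its trace is thus the fundamental class of the stack of shtukas, mapped diagonally.
\end{proof}

\subsection{Correspondences with powers of $E$}

Let $K_r$ be the function field of $X^r_{\kb}$, with absolute Galois group $\Gamma$. Then $V^{\boxtimes r}$ is a summand of the cohomology of a product of $r$ elliptic curves over $K_r$, and it is irreducible under every open subgroup of $\Gamma$. Call a representation \emph{negligible} if it has no constituent $V^{\boxtimes r}$ under any open subgroup.

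If $Z$ is a variety over $K_r$ of dimension less than $r$, then $H^*_c(Z)$ is negligible. To see this, spread out over a finite field. The $p$-adic slopes of Frobenius on $H^*_c(Z)$ lie in $[0,\dim Z]$ by \cite[Expos\'e XXI, \S5]{SGA7}. But at a point where the $r$ curves are ordinary, the slopes on any twist of $V^{\boxtimes r}$ span an interval of length $r$. The same then holds for Deligne-Mumford stacks of dimension less than $r$.

\begin{lemma}\label{lem:birational}
Let $\cU$ and $\cU'$ be smooth Deligne-Mumford stacks of dimension $r$ over $K_r$, and let $c:H^r_c(\cU')\to H^r(\cU)$ be given by a cycle on $\cU'\times\cU$. Let $\iota:V^{\boxtimes r}\to H^r_c(\cU')$ be a $\Gamma$-equivariant map. Then the composite $\gamma:V^{\boxtimes r}\to H^r(\cU')$ is injective if $\iota$ is. If $\gamma$ is algebraic, so is $c\circ\iota$.
\end{lemma}

\begin{proof}
Work modulo negligible representations. Removing a nowhere dense closed substack does not change $H^r_c$ or $H^r$. We may therefore discard all but finitely many components of $\cU'$ and shrink the rest. By de Jong's theorem, after a finite extension of $K_r$ we may assume that $\cU'$ has a finite \'etale cover $P^\circ$, of constant degree $n$, which is dense and open in a smooth projective variety $P$. The maps $H_c^r(P^\circ)\to H^r(P)\to H^r(P^\circ)$ are isomorphisms modulo negligible representations. This proves the first claim.

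Pull back the cycles giving $\gamma$ and $c$ to $P^\circ$ and take closures. We obtain algebraic maps $V^{\boxtimes r}\to H^r(P)\to H^r(\cU)$, whose composite is algebraic because $P$ is proper. It equals $n\,c\circ\iota$ modulo negligible representations. As $V^{\boxtimes r}$ is irreducible, the two maps are equal.
\end{proof}

\begin{theorem}\label{thm:modular}
For even $r\geq 2$, every $\Gamma$-equivariant map $H^r_c(\Sht^r_{\bar K_r})\to V^{\boxtimes r}$ is algebraic.
\end{theorem}

\begin{proof}
By Poincar\'e duality these maps correspond to equivariant maps $V^{\boxtimes r}\to H^r(\Sht^r_{\bar K_r})$. By Proposition \ref{prop:spectral} they form a space of dimension two, with one line for $\m$ and one for $\m'$. Hecke operators separate the two lines, and multiplication by the function $(-1)^{\deg\cE_0}$ interchanges them. Both operations are algebraic, so it suffices to find one nonzero algebraic map.

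Suppose first that $r=2$. Take a leg $x$ of type $12$ and a leg $y$ of type $13$, with $\Phi=(1\times w\times w)\circ\Fr$. Then $c$ is a cycle on $\Sht^2\times C_x\times C_y$, where $C$ is the stack of shtukas with one moving leg and a fixed leg at $\infty$. This is a union of quotients of Drinfeld modular curves \cite[\S3.2]{YZ2}. By Drinfeld's reciprocity law \cite{Dr}, after a finite extension of constants $H_c^1(C)$ has a summand $V$, supported in one parity of the degree, on which the cup product is nonzero. The map $V\to H^1(C)$ is algebraic by Zarhin's isogeny theorem \cite{Za}.

By \eqref{eq:fuse} and Proposition \ref{prop:fourier}, the functional $c$ is nonzero on $\cH^2_2\otimes(V\boxtimes V)$ at the generic point of $x=y$. These sheaves are ind-lisse there, so $c$ is also nonzero on them at the generic point of $U^2$. Lemma \ref{lem:birational}, with $\cU'=C_x\times C_y$, now gives a nonzero algebraic map $V^{\boxtimes2}\to H^2(\Sht^2)$.

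For $r\ge4$ we use induction. Take $r-2$ legs of type $13$ followed by two of type $23$, with $\Phi=\Fr$. Then $c$ is a cycle on $\Sht^{r-2}\times\Sht^2\times\Sht^r$. The cup product is nonzero on $\cI_2\otimes\cI_2$, by the first claim of Lemma \ref{lem:birational} and Proposition \ref{prop:spectral}(3). The summands $\cI_r$ are stable under $(-1)^{\deg\cE_0}$, and creation maps $\cI_2$ into $\cI_r$. Fuse the legs of type $13$ in pairs. By \eqref{eq:fuse} and Proposition \ref{prop:fourier}, the functional $c$ is nonzero on $\cH^{r-2}_{r-2}\otimes\cI_2\otimes\cI_r$ at one point of $U^r$, and so at every point.

In the first $r-2$ variables, $\cI_2\otimes\cI_r$ is a sum of copies of $V^{\boxtimes(r-2)}$. By Proposition \ref{prop:spectral}(3), $c$ is therefore nonzero on $\cI_{r-2}\otimes\cI_2\otimes\cI_r$. Choose a copy of $V^{\boxtimes r}$ in $\cI_{r-2}\boxtimes\cI_2$ on which $c$ is nonzero. Its map to $H^r(\Sht^{r-2}\times\Sht^2)$ is algebraic by induction, and Lemma \ref{lem:birational} completes the proof.
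\end{proof}

\section{Completion of the proofs}

\subsection{Functionals on Clifford algebras}

The following linear algebra is essentially that of \cite[\S3]{LiW}.

\begin{lemma}\label{lem:clifford}
Let $(z_r)$ be multilinear forms on a quadratic space $(M,b)$, indexed by even $r\ge0$ and not all zero, which satisfy \eqref{eq:cliff} and \eqref{eq:cyc} for an isometry $\phi$ and some $\kappa\neq0$. Let $M_1$ be the generalized $1$-eigenspace of $\phi$, and $n$ its dimension. Then $n$ is even, and the antisymmetrization of $z_n|_{M_1^{\otimes n}}$ is nonzero.
\end{lemma}

\begin{proof}
By \eqref{eq:cliff} the $z_r$ define an even functional $z$ on the Clifford algebra with relations $mm'+m'm=\kappa b(m,m')$. By \eqref{eq:cyc}, $z(ma)=-z(a\,\phi m)$ for $m\in M$ and odd $a$. Moving $\phi m$ back past $a$ expresses $z((1-\phi)m\cdot a)$ through values on shorter words. As $1-\phi$ is invertible on $M_1^\perp$, induction on the length shows that $z$ is determined by its restriction to the Clifford algebra of $M_1$. This restriction is therefore nonzero.

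On $M_1$ we have $\phi(m)=gmg^{-1}$ for an even unipotent element $g$ of the Clifford algebra. The functional $z'(a)=z(ag^{-1})$ satisfies $z'(ma)=-z'(am)$ for odd $a$. Choose an orthonormal basis $e_1,\dots,e_n$ of $M_1$, with monomials $e_I$. If $|I|$ is even and $j\notin I$, then
\[
z'(e_je_je_I)=-z'(e_je_Ie_j)=-z'(e_je_je_I),
\]
so $z'(e_I)=0$. Hence $n$ is even, and $z'$ is a nonzero multiple of the coefficient of $e_1\cdots e_n$. So $z(e_1\cdots e_n)=z'(e_1\cdots e_ng)$ is a nonzero multiple of the coefficient of $1$ in $g$. That coefficient is the normalized trace of multiplication by $g$, which is $1$. Finally, $z_n$ is alternating on orthogonal vectors by \eqref{eq:cliff}.
\end{proof}

\subsection{The proof of Theorem \ref{thm:A}}\label{ss:A}

We begin with the situation of \S\ref{s:cycles}.

\begin{proposition}\label{prop:special}
Under the hypotheses of \S\ref{s:cohomology} and \S\ref{s:cycles}, the line $\det M_1(E/F')$ is algebraic.
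\end{proposition}

\begin{proof}
Let $r=\dim M_1(E/F')$, which we may assume positive. By Propositions \ref{prop:nonzero} and \ref{prop:relations} and Lemma \ref{lem:clifford}, projecting $z_r$ to $M_1^{\otimes r}$ and antisymmetrizing gives a generator of $\det M_1$. Both operations are algebraic on $S'^r$, where $S'$ is the elliptic surface of $E/F'$. So it suffices to show that $z_r$ is algebraic.

By Theorem \ref{thm:modular}, the projection $\cH^r_r\to V^{\boxtimes r}$ to the summand at $\m$ is given at the generic point by a cycle. Average this cycle over $\Gamma$, take its closure in $\Sht^r\times_{U^r}S_U^r$, and project to the part where inversion on each elliptic curve acts by $-1$. We obtain a cycle $\beta$ which defines a map
\[
\beta:Rf_!\Qlb\to V^{\boxtimes r}[-r]
\]
over $U^r$. On $\cH_r^r$ it is still the projection, as this sheaf is ind-lisse.

By finite generation and Proposition \ref{prop:spectral}, there is a $T\in\mathscr H$ with $T\equiv1\pmod\m$ which kills $\cH^b_r$ for all $b\ne r$. For large $n$ the class of $T^n\cZ_r$ therefore comes from the cohomology of the truncation $\tau_{\le r}Rf_!\Qlb$. On this truncation $\beta$ factors through $\cH_r^r[-r]$. Hence $\beta$ sends the class to $z_r$.

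The cycle $T^n\cZ_r$ is proper over $U'^r$, so its image under $\beta$ is an algebraic cycle on $(S'_{U'})^r$. Take its closure in $S'^r$. The restriction map $H^*(S')\to H^1(U',V)$ is the projection to $M$ followed by the inclusion. So the component of the closure in $M^{\otimes r}$ is $z_r$.
\end{proof}

To reduce to this case we need three results from the literature.
\begin{enumerate}
\item[(i)] Every non-isotrivial $E/F$ becomes semistable, with a place of split multiplicative reduction, over a finite separable extension in which its analytic rank is unchanged \cite[Theorem 1.2]{Ul}.
\item[(ii)] Let $E/F$ be non-isotrivial and semistable. After any constant extension of sufficiently large degree, there is a ramified quadratic extension, split at all bad places, such that the corresponding twist of $E$ has analytic rank at most one. This is the case $d=2$ of \cite[Theorem 5.2]{Ul}.
\item[(iii)] An elliptic curve of analytic rank one over a global function field has rank one \cite{Qiu}.
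\end{enumerate}

\begin{proof}[Proof of Theorem \ref{thm:A}]
For a finite separable extension $F_1/F$, pullback embeds $M_1(E/F)$ in $M_1(E/F_1)$, and has an algebraic left inverse. Suppose that the orthogonal complement of the image is spanned by points, and that $\det M_1(E/F_1)$ is algebraic. Contracting with those points shows that $\det M_1(E/F)$ is algebraic.

The complement is zero for the extension in (i), and for a constant extension of large prime degree. For the quadratic extension in (ii) it is spanned by points, by (iii). Apply (i), and then apply (ii) twice, using constant extensions of large prime degree. After the first application of (ii) the bad places have even total degree. The second provides the cover $X'\to X$ of Proposition \ref{prop:special}. Thus $\det M_1(E/F)$ is spanned by a $\Qlb$-linear combination of cycles over $\kb$.

The antisymmetrized projector onto this line has rational coefficients, so some cycle with rational coefficients spans it. Frobenius acts trivially on the line, so we may average this cycle over its conjugates to define it over $k$.
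\end{proof}

\subsection{The proofs of Theorems \ref{thm:B} and \ref{thm:C}}\label{ss:BC}

The projected cycle just constructed has nonzero self-intersection, because the cup product on $M_1$ is nondegenerate. Its class therefore spans $\det M_1$ in $\ell$-adic cohomology for every $\ell\neq p$, and also in crystalline cohomology, which we use for $\ell=p$. In each case $M_1$ has dimension $r$, and the corank of the $\ell^\infty$-Selmer group is the dimension of $\ker(\Fr-1)$ on $M_1$; see \cite{Ta,Mi} and \cite[\S3.5]{KT}.

\begin{proof}[Proof of Theorem \ref{thm:B}]
The height pairing is nondegenerate on the span of $E(F)$ in $M_1$. Let $N$ be the orthogonal complement of this span, of dimension $n=r-\rank E(F)$. It contains no nonzero algebraic class. Contracting the cycle of Theorem \ref{thm:A} with a basis of $E(F)\otimes\Q$ shows that $\det N$ is algebraic.

The endomorphism $\delta=\Fr-\Fr^{-1}$ of $N$ is nilpotent and skew. Its kernel is $\ker(\Fr-1)|_N$, whose dimension is the corank of $\Sha(E/F)[\ell^\infty]$. Viewed in $\bigwedge^2N$, it is an algebraic class on $S^2$.

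Suppose that the kernel has dimension one. Then $\delta$ has rank $n-1$, which is therefore even, and $\delta^{\wedge(n-1)/2}$ is a nonzero algebraic element of $\bigwedge^{n-1}N$. Contracting it with $\det N$ gives a nonzero algebraic class in $N$. This contradiction proves the first assertion.

Under either hypothesis of (1), the corank of $\Sha(E/F)[\ell^\infty]$ is at most one for some $\ell$. So it is zero, and the conjecture follows from \cite{Ta,Mi,KT}. In (2) we have $n\le3$. A nonzero nilpotent skew endomorphism of $N$ would then have rank two, forcing $n=3$ and a kernel of dimension one. Hence $\delta=0$, which is the claim.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:C}]
By hypothesis there are permutation representations $P_1,P_2$ with $\tau\oplus P_1\cong P_2$. In particular $\tau$, and this isomorphism, can be defined over $\Q$. Regard the elliptic surface of $E/K$ as a variety over $k$, and form $M_1(E/K)$ using the Frobenius of $k$. For a rational representation $P$ set
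\[
D(P)=\Hom_{\Gal(K/F)}(P,M_1(E/K)).
\]
This space is cut out by an algebraic projector, and has dimension $\ord_{s=1}L(E,P,s)$.

If $P$ is induced from the trivial representation of $\Gal(K/F_1)$, then $D(P)=M_1(E/F_1)$. If $F_1$ has a larger field of constants, projection to one geometric component identifies this space with the one formed over that field, and the inverse is a polynomial in Frobenius. So $\det D(P_1)$ and $\det D(P_2)$ are algebraic by Theorem \ref{thm:A}. The decomposition $D(P_2)=D(\tau)\oplus D(P_1)$ is algebraic, and the cup product on $D(P_1)$ is nondegenerate. Contracting shows that $\det D(\tau)$ is algebraic. As $D(\tau)$ is a line, it is spanned by divisor classes, and these come from $E(K)$.
\end{proof}

\end{document}
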